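\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\BA}{\mathbb A}
\newcommand{\WW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bv}{\mathbf v}
\newcommand{\bB}{\mathbf B}
\newcommand{\oZ}{\mathring Z}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
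\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Coulomb branches and geometric Satake]{Coulomb branches, zastava spaces and geometric Satake for symmetrizable Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the description of Coulomb branches with symmetrizers, given by Nakajima and Weekes in finite type, to every symmetrizable Kac-Moody algebra. The unframed Coulomb branch is the affine closure of the space of based maps to the Kashiwara flag scheme. Using this, we prove the geometric Satake conjecture of Braverman, Finkelberg and Nakajima in all symmetrizable types. Finally, we show that the resulting action is the one which Nakajima proposed to construct by reduction to rank one.
\end{abstract}

\maketitle

\section{Introduction}

Fix a symmetrizable Cartan matrix $(c_{ij})_{i,j\in I}$ and positive integers $d_i$ with $d_ic_{ij}=d_jc_{ji}$. Let $\g$ be its Kac-Moody algebra and $\g^\vee$ the Langlands dual. To a dominant coweight $\lambda$ and a coweight $\mu\le\lambda$, Nakajima and Weekes \cite{NW} attach a Coulomb branch $\cM(\lambda,\mu)$, extending the symmetric case \cite{BFN2,BFN3}. We use the definition in \cite[Appendix C]{NW}. It coincides with the one in \cite[\S2]{NW} if one of $c_{ij}$, $c_{ji}$ always divides the other, hence in all symmetric, finite and affine types.

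The main result \cite[Theorem 4.1]{NW} is about finite type. It identifies these varieties with zastava spaces and with generalized slices in the affine Grassmannian. As a consequence, the hyperbolic stalks of their intersection complexes add up to the irreducible $\g^\vee$-module $V(\lambda)$. Nakajima and Weekes expect this consequence to hold for every symmetrizable $\g$. For symmetric $\g$ it is \cite[Conjecture 3.25]{BFN3}.

In this paper we remove the finite type hypothesis. We first show that the space $\oZ^\alpha$ of based maps from $\mathbb P^1$ to the Kashiwara flag scheme is an open subset of the unframed Coulomb branch, with complement of codimension at least two (Theorem \ref{thm:zastava}). The same theorem describes the positive part and the framed Coulomb branch. This confirms an expectation of Finkelberg \cite{F}. It also shows that the factorization morphism of $\oZ^\alpha$ is equidimensional, as conjectured in \cite[\S2]{BFG} and proved there in finite and affine types.

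Our main result is the geometric Satake conjecture for all symmetrizable $\g$ (Theorem \ref{thm:satake}). The torus fixed locus of $\cM(\lambda,\mu)$ is a point if $V(\lambda)_\mu\ne0$, and is empty otherwise. The attracting set $\fA(\lambda,\mu)$ is Lagrangian in each symplectic leaf that it meets. Writing $\Phi$ for the hyperbolic stalk, we have canonical isomorphisms
\[
\bigoplus_\mu\Phi\bigl(\IC(\cM(\lambda,\mu))\bigr)\cong\bigoplus_\mu H^{BM}_{\mathrm{top}}(\fA(\lambda,\mu))\cong V(\lambda).
\]
The generators $e_i$ act by intersecting cycles with a boundary divisor. Nakajima \cite[\S1(ii)]{N} refined the conjecture by a provisional construction of $e_i$, $f_i$ through hyperbolic restriction to type $A_1$. We prove that his operators are well defined and agree with ours (Theorem \ref{thm:levi}). We do not treat the further conjectures in \cite{BFN3,N} on tensor products, or on how leaves meet the fixed loci of subtori.

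Outside finite type, the conjecture was known in affine type $A$ \cite{N}. Evidence in symmetric types was given by Leroux-Lapierre \cite{L}, and Finkelberg, Krylov and Mirkovi\'c \cite{FKM} made a related conjecture on central fibers. Bouthier and Vasserot \cite{BV} obtain a Satake equivalence for affine Kac-Moody groups, using the double affine Grassmannian in place of Coulomb branches. In symmetric types, the criterion for the existence of a fixed point also follows from the Hikita conjecture, for which see \cite{O}; its non-symmetric version is the subject of \cite{VV}.

Several of our arguments adapt known ones. Cutting cycles by a boundary divisor goes back to Mirkovi\'c and Vilonen \cite{MV}, and in finite type it computes $e_i$ by Baumann, Kamnitzer and Knutson \cite{BKK}. Lemma \ref{lem:perfect} is a form of the rank one reduction which defines crystals in \cite{BG,BFG}. The gluing in Theorem \ref{thm:zastava}(2) is Teleman's \cite{T}. Proposition \ref{prop:poisson} uses the same leading term calculation as Webster \cite[\S2.4, Lemma 3.2]{W2}.

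The paper is organized as follows. In \S\ref{sec:coord} we describe the coordinate rings in convenient variables. In \S\ref{sec:zastava} we compare Coulomb branches with spaces of based maps. In \S\ref{sec:central} we construct $V(\lambda)$ from the components of central fibers. In \S\ref{sec:attr} we prove the Satake correspondence, and in \S\ref{sec:levi} its refinement.

\section{Coordinates}\label{sec:coord}

\subsection{Localization}
As in \cite{NW}, $\alpha_i$ are the simple coroots and $\alpha_i^\vee$ the simple roots of $\g$, with $\langle\alpha_i,\alpha_j^\vee\rangle=c_{ij}$. Put
\[
\alpha=\lambda-\mu=\sum\bv_i\alpha_i,\qquad|\alpha|=\sum\bv_i,\qquad\lambda_i=\langle\lambda,\alpha_i^\vee\rangle.
\]
The gauge and framing spaces have dimensions $\bv_i$ and $\lambda_i$. Let $\cA$ be the coordinate ring of $\cM(\lambda,\mu)$, and $\cA_0$ that of the unframed branch $\cM^\alpha=\cM(0,-\alpha)$.

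Let $X=\bigsqcup X_i$ with $\#X_i=\bv_i$. Order $X$ compatibly with a fixed total order on $I$. For $p\in X_i$, $q\in X_j$ we write $d_p=d_i$, $\lambda_p=\lambda_i$, $c_{pq}=c_{ij}$. Let $S=\CC[w_p:p\in X]$, with fraction field $\KK$. Put $\WW=\prod\mathfrak S(X_i)$ and $\Lambda=S^\WW$. Then $\BA^\alpha=\Spec\Lambda$ is the space of colored divisors, or of tuples of monic polynomials $A_i(z)=\prod_{p\in X_i}(z-w_p)$. All maps to $\BA^\alpha$ are denoted by $\pi$.

Localization embeds $\cA$ in $\KK[\mathsf u_p^{\pm1}]^\WW$. The only nonzero Poisson brackets of the generators are $\{\mathsf u_p,w_p\}=d_p\mathsf u_p$. We remove the dependence on the orientation by using the variables
\[
x_p=\mathsf u_p\,w_p^{-\lambda_i}\,\frac{\prod_{i\to j}A_j(w_p)^{-c_{ji}}}{\prod_{q\in X_i\setminus\{p\}}(w_p-w_q)}\qquad(p\in X_i).
\]
They satisfy
\begin{equation}\label{eq:bracket}
\{x_p,w_q\}=\delta_{pq}d_px_p,\qquad\{x_p,x_q\}=-\frac{d_pc_{pq}\,x_px_q}{w_p-w_q}\quad(p\neq q).
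\end{equation}
The torus $T=(\CC^\times)^I$ acts on $\cM(\lambda,\mu)$, scaling $x_p$ by $t_i$ for $p\in X_i$. For $\nu\in\ZZ^X$ put
\begin{equation}\label{eq:m}
m_\nu=x^\nu\prod_pw_p^{\lambda_p\max(\nu_p,0)}\prod_{p<q}(w_p-w_q)^{c_{pq}\min(d_p\nu_p,\,d_q\nu_q)/d_q}.
\end{equation}
Up to sign, this is the abelian monopole class of \cite[Appendix C]{NW} divided by the Euler class of the tangent space at $\nu$ to its orbit in the affine Grassmannian. Call $\nu$ dominant if it is nonincreasing on each $X_i$.

We use the following facts about the definition. They are proved in \cite[\S\S5, 6]{BFN2}. For the case with symmetrizers see \cite[\S2(iv), Appendix C]{NW}, \cite{W1} and \cite[\S2]{W2}.

\begin{itemize}
\item[(A)] $\cA$ is a finitely generated normal domain of dimension $2|\alpha|$, closed under the bracket.
\item[(B)] There is a $\Lambda$-linear isomorphism $\bigoplus_{\nu\text{ dominant}}S^{\WW_\nu}\to\cA$, written $f\mapsto M_{\nu,f}$. The $x^\nu$-term of $M_{\nu,f}$ is $fm_\nu$, and all exponents of $x$ in $M_{\nu,f}$ lie in the convex hull of $\WW\nu$.
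\item[(C)] Let $\fp\subset S$ be a prime of height one. Call it a \emph{root prime} if it is generated by $h=w_p-w_q$ with $p,q$ in the same $X_i$. In that case
\[
\cA\otimes_\Lambda S_\fp=\mathcal E_\fp\bigl[(h^2\textstyle\prod_rx_r)^{-1}\bigr],\qquad\mathcal E_\fp=S_\fp[hx_p,\ x_p+x_q,\ x_r\ (r\ne p,q)].
\]
Otherwise $\cA\otimes_\Lambda S_\fp=\bigoplus_{\nu\in\ZZ^X}S_\fp m_\nu$.
\end{itemize}

We call $fm_\nu$ the leading term of $M_{\nu,f}$. Leading terms are compatible with products and brackets. They span the algebra $\gr\cA=\bigoplus_{\nu\text{ dominant}}S^{\WW_\nu}m_\nu$.

\subsection{Positive and negative parts}
For a convex $\WW$-stable set $\Omega\subset\mathbb R^X$, let $\cA_\Omega$ consist of the elements with all exponents in $\Omega$. By the triangularity in (B), it is the free $\Lambda$-module spanned by the $M_{\nu,f}$ with $\nu\in\Omega$. The nonnegative and nonpositive orthants give subalgebras $\cA^+$ and $\cA^-$. The ring $\cA^+=\cA\cap\KK[x]$ is normal. By (C),
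\begin{equation}\label{eq:plus}
\cA^+\otimes_\Lambda S_\fp=\mathcal E_\fp\quad\text{at a root prime},\qquad\cA^+\otimes_\Lambda S_\fp=\bigoplus_{\nu\in\ZZ_{\ge0}^X}S_\fp m_\nu\quad\text{otherwise}.
\end{equation}
For the first equality, note that $\mathcal E_\fp$ is factorial, that $\KK[x]=\mathcal E_\fp[h^{-1}]$, and that $h$ does not divide $h^2\prod x_r$ in $\mathcal E_\fp$. A free $S$-module is the intersection of its localizations in height one. So membership in $\cA$ or $\cA^+$ can be tested by (C) or \eqref{eq:plus}.

Put $Z^\alpha=\Spec\cA_0^+$. This is $\Spec H_*^{G_{\mathcal O}}(\mathcal R^+)$ in the notation of \cite{NW}. Fix a common multiple $N$ of the $d_i$. Let $s=s_\alpha$ be the monomial \eqref{eq:m} for $\lambda=0$ and $\nu_p=N/d_p$. By (C) it is a unit of $\cA_0$. Hence $\cM^\alpha$ is the open subset $s\ne0$ of $Z^\alpha$.

Let $\tau$ be the $\KK$-algebra automorphism $x_p\mapsto w_p^{\lambda_p}x_p$. Let $\ell$ be the convex function $\ell(\nu)=\sum_p\max(-\nu_p,0)$.

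\begin{Lemma}\label{lem:basic}
\textup{(1)} The algebras $\gr\cA$ and $\cA^\pm$ are finitely generated, and $\cA_{\ell\le n}=\cA^+\cdot\cA^-_{\ell\le n}$. In particular $\cA=\cA^+\cdot\cA^-$.

\textup{(2)} The $\KK$-linear map $m_\nu\mapsto m_{-\nu}$ induces an algebra involution $*$ of $\cA$ exchanging $\cA^\pm$.

\textup{(3)} We have $\cA^+=\tau(\cA_0^+)$, $\cA^-=\cA_0^-$ and $\cA=\cA_0\cap\tau(\cA_0)$. In particular $\cM^\alpha$ is the open subset $s^{-1}\ne0$ of $\cM(\lambda,\mu)$.
\end{Lemma}

\begin{proof}
(1) Compare \cite[Proposition 6.8]{BFN2} and \cite[\S5]{NW}. For dominant $\nu,\nu'$ we have $S^{\WW_\nu}S^{\WW_{\nu'}}=S^{\WW_{\nu+\nu'}}$. Indeed, $S^{\WW_\nu}$ is generated by the power sums over the sets $X_i$ and over those initial segments after which $\nu$ drops. The hyperplanes $\nu_p=0$ and $d_p\nu_p=d_q\nu_q$ cut the dominant cone into finitely many closed rational cones. On each of them $m_\nu m_{\nu'}=m_{\nu+\nu'}$. Gordan's lemma gives finite generation. The positive and negative parts $\nu^\pm$ of $\nu$ lie in a common cone. So $M_{\nu,f}$ is a sum of products $M_{\nu^+,g}M_{\nu^-,g'}$ up to lower terms, and we conclude by induction on the dominance order.

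(2) Each exponent in \eqref{eq:m} is the sum of a linear and an even function of $\nu$. Thus $*$ is an automorphism of $\KK[x^{\pm1}]$, and only root primes need checking. The ring $\mathcal E_\fp$ does not change if $x_p,x_q$ are multiplied by units of $S_\fp$ which are congruent modulo $h$. Up to such units, $*$ sends $x_p,x_q$ to $h^{-2}x_p^{-1},h^{-2}x_q^{-1}$. Their sum is $(x_p+x_q)/(h^2x_px_q)$, as required.

(3) By the same remark, $\tau$ preserves $\mathcal E_\fp$. At the other primes the equalities are read off from \eqref{eq:m}.
\end{proof}

Let $\epsilon_p$ be the standard basis of $\ZZ^X$. Define $B_i\in\cA_0^+[z]$, $C_i\in\cA_0^-[z]$ and $P_i\in\Lambda[z]$ by
\[
\frac{B_i}{A_i}=\sum_{p\in X_i}\frac{x_p}{z-w_p},\qquad\frac{C_i}{A_i}=\pm\sum_{p\in X_i}\frac{m_{-\epsilon_p}}{z-w_p},\qquad P_i=\prod_{j\ne i}A_j^{-c_{ji}}.
\]
Evaluation at $z=w_p$ shows that $B_iC_i\equiv P_i\bmod A_i$ for a suitable sign, which we fix. If $\alpha=n\alpha_i$, the coefficients of $A_i,B_i$ identify $Z^\alpha$ with $\BA^{2n}$ \cite[Remark 3.15]{BFN3}, and $s=\pm\operatorname{Res}(A_i,B_i)^{N/d_i}$.

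\subsection{Factorization and boundary}
Let $\alpha=\beta+\gamma$. Consider the open subset of $\BA^\beta\times\BA^\gamma$ where the two divisors have disjoint supports. It is \'etale over $\BA^\alpha$. By \eqref{eq:plus}, the pullback of $Z^\alpha$ to this subset equals the restriction of $Z^\beta\times Z^\gamma$. The identification is the identity in the variables $w,x$. Under it $s_\alpha$ is $s_\beta s_\gamma$ times a unit on the base. If the second divisor also avoids $0$, then (C) identifies in the same way $\cM(\lambda,\lambda-\alpha)$ with $\cM(\lambda,\lambda-\beta)\times\cM^\gamma$. We refer to both identifications as \emph{factorization}.

The next lemma constructs the maps which add a defect. For symmetric types compare \cite{MW}.

\begin{Lemma}\label{lem:boundary}
Let $p$ be the last element of $X_i$. Setting $x_p=0$ defines a finite morphism $Z^{\alpha-\alpha_i}\times\BA^1\to Z^\alpha$, where $w_p$ is the coordinate on $\BA^1$. Its restriction to $w_p=0$ is a closed embedding $\iota_i\colon Z^{\alpha-\alpha_i}\to Z^\alpha$. The images of these finite morphisms, for all $i$ with $\bv_i>0$, have union $\{s=0\}$.
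\end{Lemma}

\begin{proof}
The substitution sends $m_\nu$ to zero if $\nu_p>0$, and to the corresponding monomial for $\alpha-\alpha_i$ if $\nu_p=0$. At the root prime $(w_p-w_q)$ it sends the generators $hx_p$, $x_p+x_q$ to $0$, $x_q$. At the other root primes it preserves generators other than $x_p$. By \eqref{eq:plus} it therefore maps $\CC[Z^\alpha]$ into $\CC[Z^{\alpha-\alpha_i}][w_p]$.

For dominant $\nu$ with $\nu_p=0$, it preserves the leading term of $M_{\nu,f}$. Moreover $S^{\WW_\nu}[w_p]$ is the ring of invariants of the stabilizer of $p$ in $\WW_\nu$. By induction on $\nu$, the image together with $w_p$ generates the target. Since $w_p$ is integral over $\Lambda$, the first two assertions follow.

All the substitutions kill $s$. If they all kill $f$, then every exponent of $f$ has all entries at least $1$. Hence $f^N/s\in\cA_0\cap\KK[x]=\cA_0^+$. This proves the last assertion.
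\end{proof}

The maps $\iota_i$ commute, so we regard $Z^\beta$ as a subvariety of $Z^\alpha$ for $0\le\beta\le\alpha$. Let $\cF^\alpha\subset\cM^\alpha$ and $\overline\cF{}^\alpha\subset Z^\alpha$ be the fibers over $0\in\BA^\alpha$. By flatness they have pure dimension $|\alpha|$.

For $\beta=\sum\beta_i\alpha_i$, let $\nu_\beta$ equal $N/d_i$ on the first $\beta_i$ elements of each $X_i$, and zero elsewhere. Put $\sigma_\beta=M_{\nu_\beta,1}\in\cA_0^+$. Each exponent of $\sigma_\beta$ has at least $\beta_i$ nonzero entries in $X_i$, with equality for all $i$ only on $\WW\nu_\beta$. So $\sigma_\beta$ restricts to $s_\beta$ on $Z^\beta$, and it vanishes on $Z^{\gamma}$ unless $\beta\le\gamma$. With Lemma \ref{lem:boundary} this gives
\begin{equation}\label{eq:strata}
\overline\cF{}^\alpha=\bigsqcup_{0\le\beta\le\alpha}\cF^\beta.
\end{equation}
In particular $\cF^\alpha$ is dense in $\overline\cF{}^\alpha$. The torus $T$ contracts $\overline\cF{}^\alpha$ to the point $\cF^0$.

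\section{Zastava spaces}\label{sec:zastava}

\subsection{Based maps}
Let $E_i,F_i$ be the Chevalley generators of $\g$. Let $U$ be the pro-unipotent group of the completed negative part of $\g$. It is a semidirect product $U^i\rtimes\exp(\CC F_i)$, and $\exp(\CC E_i)$ acts on $U^i$ by conjugation.

Let $L_i$ be the $i$-th fundamental module, with highest weight vector $\xi_i$. The group $U$ acts on the product of its weight spaces. Coordinates of vectors refer to a weight basis containing $\xi_i$ and $F_i\xi_i$. The map $u\mapsto(u\xi_i)_i$ identifies $U$ with the big cell of the Kashiwara flag scheme in its Pl\"ucker embedding. In particular the coordinates of the $u\xi_i$ generate $\CC[U]$. The common stabilizer of the $\xi_j$ with $j\ne i$ is $\exp(\CC F_i)$.

The scheme $Q^\alpha$ of based quasi-maps \cite[\S\S1, 2]{BFG} has the following description. An $R$-point consists of $(A_i)\in\BA^\alpha(R)$ and a coset $u\in U(R[z])\backslash U(R((z^{-1})))$ such that all coordinates of the vectors
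\[
\phi_i=A_i\,u\xi_i
\]
lie in $R[z]$. Each coset has a unique representative in $U(R[[z^{-1}]])$ equal to $1$ at infinity, and we use it by default. Thus $Q^\alpha$ is affine, and its ring is generated by the coefficients of the coordinates of the $\phi_i$. We consider two open subschemes
\[
\oZ^\alpha\subset Q^\alpha_\circ\subset Q^\alpha.
\]
The space of \emph{based maps} $\oZ^\alpha$ is the locus where no $\phi_i$ has a zero on $\BA^1$. The scheme $Q_\circ^\alpha$ is the locus where no two of the $\phi_i$ have a common zero.

These schemes factorize \cite[\S2]{BFG}; we recall how. Suppose $A_i=A_i'A_i''$, where $A'=\prod A_i'$ and $A''=\prod A''_i$ generate the unit ideal of $R[z]$. The element $u$ lies in $U(R[z]_{A'A''})$. By partial fractions and induction on the height of roots, this group is the product of $U(R[z]_{A'})$ and $U(R[z]_{A''})$, which intersect in $U(R[z])$. So the coset $u$ is equivalent to a pair of cosets $u',u''$ with poles along $A'$ and $A''$ respectively, such that $u(u')^{-1}$ is regular along $A'$ and $u(u'')^{-1}$ along $A''$. All the conditions above are local in $z$.

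If $\alpha=n\alpha_i$, then $u$ fixes $\xi_j$ for $j\ne i$. Hence $\phi_i=A_i\xi_i+B_iF_i\xi_i$, with $B_i$ an arbitrary polynomial of degree less than $n$. Therefore
\begin{equation}\label{eq:rankone}
Q^{n\alpha_i}=Q_\circ^{n\alpha_i}=Z^{n\alpha_i},\qquad\oZ^{n\alpha_i}=\cM^{n\alpha_i}.
\end{equation}
For any $\alpha$, factorization now identifies $Q^\alpha$ with $Z^\alpha$ over the locus where the $w_p$ are distinct. The $F_i\xi_i$-coordinate of $\phi_i$ corresponds to $B_i$, since its quotient by $A_i$ is the image of $u$ in $U/U^i$.

\subsection{Root subgroups}
The group $\exp(tE_i)$ acts on $Q^\alpha$ through the vectors $\phi_j$. Explicitly, it replaces $A_i$ by $A_i+tB_i$, keeps $B_i$ and the other $A_j$, and conjugates the $U^i$-component of $u$. It preserves $\oZ^\alpha$ and $Q_\circ^\alpha$. Let $\delta_i$ be the corresponding derivation, so that $\delta_i\phi_j=E_i\phi_j$.

\begin{Lemma}\label{lem:flow}
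Where the $w_p$ are distinct, $\delta_i=-d_i^{-1}\{\sum_{p\in X_i}x_p,\ \cdot\ \}$. This derivation preserves $\cA_0^+$, is locally nilpotent on it, and kills $s$.
\end{Lemma}

\begin{proof}
Clearly $\delta_iw_q=0$ for $q\notin X_i$. By \eqref{eq:bracket}, it remains to check that $\delta_iw_p=-x_p$ for $p\in X_i$, and that
\[
\delta_ix_q=-c_{ij}\,x_q\sum_{p\in X_i\setminus\{q\}}\frac{x_p}{w_q-w_p}\qquad(q\in X_j).
\]
For the variables of color $i$, compare polar parts in $\delta_i(B_i/A_i)=-(B_i/A_i)^2$. For $j\ne i$, write $u=g\exp(x_qF_j/(z-w_q))$ with $g$ regular at $w_q$. Then $\phi_j(w_q)=B_j(w_q)\,g(w_q)F_j\xi_j$. The image of $g$ in $U/U^i$ is $B_i/A_i$, and $E_iF_iF_j\xi_j=-c_{ij}F_j\xi_j$. So $\delta_iB_j(w_q)=-c_{ij}B_j(w_q)B_i(w_q)/A_i(w_q)$, which is the required formula.

Being Hamiltonian, $\delta_i$ preserves $\cA_0$. It also preserves $\KK[x]$, hence $\cA_0^+$. For $q\in X_j$ with $j\ne i$, it kills $\hat x_q=x_qA_i(w_q)^{c_{ij}}$. Let $R$ be the polynomial ring over $\KK'=\CC(w_q:q\notin X_i)$ in these $\hat x_q$ and the coefficients of $A_i,B_i$. Then $\delta_i$ is locally nilpotent on $R$.

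We claim that $\cA_0^+\subset R$. This can be tested at the height one primes of $\KK'[w_p:p\in X_i]$. At a root prime both sides give $\mathcal E_\fp$. At any other prime $R$ gives $S_\fp[x_p,\hat x_q:p\in X_i,\ q\notin X_i]$. This contains $m_\nu$ for $\nu\in\ZZ_{\ge0}^X$, because the exponent of $w_p-w_q$ in \eqref{eq:m} is at least $c_{pq}\nu_q$. The claim follows. Finally, $s$ is the product of $\operatorname{Res}(A_i,B_i)^{N/d_i}\prod\hat x_q^{N/d_q}$ and an element of $\KK'$, so $\delta_is=0$.
\end{proof}

Since $L_j$ is irreducible, each coordinate of $\phi_j$ is a linear combination of the polynomials $\delta_{i_1}\cdots\delta_{i_k}A_j$. These lie in $\cA_0^+[z]$. So the generic identification extends to a morphism
\[
\Theta\colon Z^\alpha\to Q^\alpha
\]
over $\BA^\alpha$. It is equivariant for the free product $\Gamma$ of the groups $\exp(\CC E_i)$. It respects factorization, and it turns $\iota_i$ into the map which multiplies $A_i$ by $z$ and keeps $u$. Indeed, both statements can be checked where the $w_p$ are distinct, the second one on $Z^{\alpha-\alpha_i}\times\BA^1$.

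\subsection{Comparison}
Where $\prod A_i(0)\ne0$, the coset $u$ is determined by its restriction to $z\neq0$. So conjugation by $z^\lambda$ defines an automorphism of this open subset of $\oZ^\alpha$. Let $\oZ^\alpha_\lambda$ be the scheme obtained by gluing two copies of $\oZ^\alpha$ along this automorphism.

\begin{Theorem}\label{thm:zastava}
Let $\g$ be any symmetrizable Kac-Moody algebra. Then $\Theta$ is an isomorphism over $Q_\circ^\alpha$. It identifies $\oZ^\alpha$ with $Q^\alpha_\circ\cap\cM^\alpha$, which is smooth and is dense in every fiber of $\pi\colon Z^\alpha\to\BA^\alpha$. Moreover:

\textup{(1)} $\cM^\alpha=\Spec H^0(\oZ^\alpha,\mathcal O)$.

\textup{(2)} $\cM(\lambda,\mu)=\Spec H^0(\oZ^\alpha_\lambda,\mathcal O)$.

\textup{(3)} $Z^\alpha=\Spec H^0(Q_\circ^\alpha,\mathcal O)$.
\end{Theorem}

\begin{proof}
We prove the isomorphism, the description of $\oZ^\alpha$ and its smoothness by induction on $|\alpha|$. By \eqref{eq:rankone} we may assume that at least two $\bv_j$ are nonzero. Let $\Delta\subset\BA^\alpha$ be the locus of divisors supported at a single point. By factorization and induction, the assertions hold away from $\Delta$. They are local on $Q_\circ^\alpha$ and invariant under $\Gamma$. So it suffices to move each geometric point $\phi$ of $Q_\circ^\alpha$ away from $\Delta$ by $\Gamma$.

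Suppose that $\pi(\Gamma\phi)\subset\Delta$. Each $\exp(tE_i)$ fixes some nonconstant $A_j$, so the support point does not move. Hence $\pi$ is constant on $\Gamma\phi$. Differentiating, we find that all $\delta_{i_1}\cdots\delta_{i_k}A_j$ with $k>0$ vanish at $\phi$. Thus $\phi_j=A_j\xi_j$ for all $j$. Two of these vectors have a common zero, a contradiction.

Next we prove density, again by induction. By factorization and translation in $z$, it is enough to treat the central fiber. Let $b$ be a component of $\cF^\alpha$ with $\alpha\ne0$, and $\bar b$ its closure in $Z^\alpha$. It contains the point $\cF^0$, where $s$ vanishes. So $\bar b\cap\{s=0\}$ has dimension $|\alpha|-1$. By \eqref{eq:strata},
\begin{equation}\label{eq:nonempty}
\bar b\supset\iota_i(b')\quad\text{for some $i$ and some component $b'$ of $\cF^{\alpha-\alpha_i}$.}
\end{equation}
A general point of $b'$ is a based map. At its image under $\iota_i$ only $\phi_i$ has a zero. Hence $\bar b$ meets the open set $Q_\circ^\alpha$, and $b$ meets $\oZ^\alpha$.

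Where the $w_p$ are distinct, $\oZ^\alpha=\cM^\alpha$ and $Q_\circ^\alpha=Z^\alpha$. With density in the fibers, this shows that the complements have codimension at least two. Normality gives (1) and (3). Conjugation by $z^\lambda$ multiplies $x_p$ by $w_p^{-\lambda_p}$. So the ring of functions on $\oZ^\alpha_\lambda$ is $\cA_0\cap\tau(\cA_0)=\cA$, which is (2).
\end{proof}

\begin{Remark}
In finite type $\oZ^\alpha$ is affine, and (1) is \cite[Theorem 4.1(1)]{NW}. In general the affine closure is necessary. For $c_{12}=c_{21}=-m$, $d_1=d_2=N=1$ and $\alpha=\alpha_1+\alpha_2$, the variety $\cM^\alpha$ is given by $x_1x_2=s(w_1-w_2)^m$, $s\ne0$. It is singular when $m\ge2$.
\end{Remark}

\section{Central fibers}\label{sec:central}

\subsection{Two families of operators}\label{subsec:operators}
Let $\bB_\alpha$ be the set of irreducible components of $\cF^\alpha$. Let $H_\alpha$ be the complex vector space with basis $\bB_\alpha$, and $H=\bigoplus H_\alpha$. Thus $H_0=\CC$. Using \eqref{eq:strata}, define $e_i\colon H_\alpha\to H_{\alpha-\alpha_i}$ by
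\begin{equation}\label{eq:e}
\dv(s|_{\bar b})=\sum_i\frac N{d_i}\,\iota_i(\overline{e_ib})\qquad(b\in\bB_\alpha).
\end{equation}
This does not depend on $N$. The coefficient of $b'$ in $e_ib$ is positive if $\iota_i(b')\subset\bar b$, and is zero otherwise.

Fix $i$, and let $\mathbb L\subset\BA^{\alpha+\alpha_i}$ be the line given by $A_i=z^{\bv_i}(z-w)$ and $A_j=z^{\bv_j}$ for $j\ne i$. Factorization identifies the part of $Z^{\alpha+\alpha_i}$ over $\mathbb L\setminus0$ with $\overline\cF{}^\alpha\times\BA^1_x\times\CC^\times_w$. Let $\tilde b$ be the closure of $\bar b\times\BA^1\times\CC^\times$. Define $\psi_i\colon H_\alpha\to H_{\alpha+\alpha_i}$ by $\overline{\psi_ib}=\dv(w|_{\tilde b})$.

\begin{Lemma}\label{lem:weyl}
We have $[e_j,\psi_i]=\delta_{ij}$.
\end{Lemma}

\begin{proof}
By \eqref{eq:strata}, the set $\{s=w=0\}$ has codimension two in $\tilde b$. So $\dv(s|_{\tilde b})$ can be computed where $w\ne0$. There $s_{\alpha+\alpha_i}$ equals $s_\alpha x^{N/d_i}$ up to a unit. Hence
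\[
\dv(s|_{\tilde b})=\sum_j\frac N{d_j}\,\iota_j(\widetilde{e_jb})+\frac N{d_i}\,D,
\]
where $D$ is the image of $\bar b\times\BA^1$ under the finite map of Lemma \ref{lem:boundary}. That map is birational onto $D$, so $\dv(w|_D)=\iota_i(\bar b)$. Intersections with the Cartier divisors $s$ and $w$ commute \cite[Theorem 2.4]{Fu}. As they meet properly, this is an equality of cycles:
\[
\sum_j\frac N{d_j}\,\iota_j(\overline{e_j\psi_ib})=\sum_j\frac N{d_j}\,\iota_j(\overline{\psi_ie_jb})+\frac N{d_i}\,\iota_i(\bar b).
\]
The terms with different $j$ have no common component by \eqref{eq:strata}.
\end{proof}

\subsection{Pole orders}
Put $k_i=\deg P_i$, so that $\langle\alpha,\alpha_i^\vee\rangle=2\bv_i-k_i$. The vectors $\xi_i\wedge F_i\xi_i$ and $\bigotimes_{j\ne i}\xi_j^{\otimes(-c_{ji})}$ are highest weight vectors whose weights agree on the coroots. By complete reducibility \cite[\S10.7]{K}, they generate isomorphic $[\g,\g]$-modules. Under this isomorphism
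\begin{equation}\label{eq:wedge}
P_i\cdot(u\xi_i\wedge uF_i\xi_i)=\bigotimes_{j\ne i}\phi_j^{\otimes(-c_{ji})}.
\end{equation}
The $\xi_i$-coordinates of $u\xi_i$ and $uF_i\xi_i$ are $1$ and $0$. So every nonzero coordinate of $uF_i\xi_i$ is a coordinate of the wedge product, and $P_i\,uF_i\xi_i$ is polynomial in $z$.

A point of $\overline\cF{}^\alpha$ gives, through $\Theta$, a coset $u$ with poles only at $z=0$. Let $l_i$ and $\eta_i$ be the orders of the poles of $uF_i\xi_i$ and $B_i/A_i$ at $0$, the order being zero when there is no pole. Then $0\le l_i\le k_i$. Both functions depend only on $u$, so they are unchanged by the maps $\iota_j$. They can only drop under specialization. For $b\in\bB_\alpha$, let $l_i(b)$ and $\eta_i(b)$ be their generic values, and put
\[
\varepsilon_i(b)=\bv_i+l_i(b)-k_i.
\]

\begin{Lemma}\label{lem:perfect}
\textup{(1)} We have $\varepsilon_i(b)\ge0$. If $b'$ occurs in $e_ib$, then $\varepsilon_i(b')\le\varepsilon_i(b)-1$. If $b'$ occurs in $e_jb$ with $j\ne i$, then $\varepsilon_i(b')\le\varepsilon_i(b)-c_{ji}$.

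\textup{(2)} There is a bijection $\tilde f_i\colon\bB_{\alpha-\alpha_i}\to\{b\in\bB_\alpha:\varepsilon_i(b)>0\}$ preserving $l_i$. The vector $e_i\tilde f_ib'$ is a positive multiple of $b'$ plus components $b''$ with $\varepsilon_i(b'')<\varepsilon_i(b')$.

\textup{(3)} For $b'\in\bB_{\alpha-\alpha_i}$ we have $\eta_j(\tilde f_ib')=\eta_j(b')$ if $j\ne i$, and $\eta_i(\tilde f_ib')\le\max(\eta_i(b'),\bv_i-l_i(b'))$.
\end{Lemma}

\begin{proof}
Fix $\bv_j$ for $j\ne i$, and let $n=\bv_i$ vary. Let $Y_n\subset\overline\cF{}^\alpha$ be the locus where $\phi_j(0)\ne0$ for all $j\ne i$. By Theorem \ref{thm:zastava} it is open and dense, and $\Theta$ identifies it with the same locus in the central fiber of $Q^\alpha$. By \eqref{eq:wedge}, $u\xi_i\wedge uF_i\xi_i$ has a pole of order exactly $k_i$ on $Y_n$. Hence $n+l_i\ge k_i$. The other inequalities in (1) both say that $l_i(b')\le l_i(b)$.

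Let $Y_n^l\subset Y_n$ be the reduced locally closed subset where $l_i=l$. Suppose that $l\le k_i<n+l$. We claim that
\begin{equation}\label{eq:product}
Y_{n-1}^l\times\BA^1\to Y_n^l,\qquad(u,t)\mapsto u\exp(tz^{l-n}F_i),
\end{equation}
is an isomorphism. The multiplication keeps $uF_i\xi_i$ and the $u\xi_j$ with $j\ne i$, and it adds $tz^{l-n}uF_i\xi_i$ to $u\xi_i$. So the map is well defined. Conversely, on $Y_n^l$ the vectors $z^nu\xi_i$ and $z^luF_i\xi_i$ are regular at $0$, and the second is nonzero there. Their wedge product vanishes at $0$, because $n+l>k_i$. So at $0$ the first is $t$ times the second, for a unique regular function $t$ on $Y_n^l$. Multiplication by $\exp(-tz^{l-n}F_i)$ then gives the inverse.

The components $b\in\bB_\alpha$ with $l_i(b)=l$ correspond to the $|\alpha|$-dimensional components of $Y_n^l$. Thus \eqref{eq:product} defines the bijection $\tilde f_i$. Its restriction to $t=0$ is $\iota_i$. Hence $b'$ is the only component with $l_i=l$ in $e_i\tilde f_ib'$, which proves (2). Finally, \eqref{eq:product} keeps $B_j/A_j$ for $j\ne i$, and it adds the polar part of $tz^{l-n}$ to $B_i/A_i$. This proves (3).
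\end{proof}

\subsection{The module structure}
Let $\mathfrak n^\vee$ be the positive part of $\g^\vee$. Let $V(\lambda)$ be the irreducible $\g^\vee$-module of highest weight $\lambda$, with a fixed highest weight vector. Put
\[
\bB(\lambda)=\{b:\eta_i(b)\le\lambda_i\text{ for all }i\},
\]
and let $H(\lambda)\subset H$ be its span.

\begin{Theorem}\label{thm:module}
The operators $e_i$ define an action of $\mathfrak n^\vee$, for which $H$ is the graded dual of $U(\mathfrak n^\vee)$. The subspace $H(\lambda)$ is a submodule. There is a unique graded isomorphism of $\mathfrak n^\vee$-modules $H(\lambda)\cong V(\lambda)$ which sends $1\in H_0$ to the highest weight vector. Here degree $\alpha$ corresponds to weight $\lambda-\alpha$.
\end{Theorem}

\begin{proof}
By Lemma \ref{lem:perfect}(1),(2), $\ker e_i$ is spanned by the $b$ with $\varepsilon_i(b)=0$. By \eqref{eq:nonempty}, it follows that $\bigcap_i\ker e_i=H_0$.

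Since $[e_i,\psi_i]=1$ and $e_i$ is locally nilpotent, $H=\bigoplus_n\psi_i^n(\ker e_i)$. For $j\ne i$, the operator $(\ad e_i)^{1-c_{ji}}e_j$ commutes with $\psi_i$ by Lemma \ref{lem:weyl}. On $\ker e_i$ it equals $e_i^{1-c_{ji}}e_j$, which vanishes there by Lemma \ref{lem:perfect}(1). So the Serre relations hold, and $\mathfrak n^\vee$ acts \cite[Theorem 9.11]{K}.

Send $v\in H$ to the functional which takes $a\in U(\mathfrak n^\vee)$ to the $H_0$-component of $av$. This is a module map to the graded dual $U(\mathfrak n^\vee)^*$. It is injective since $\bigcap\ker e_i=H_0$. The same rule embeds $V(\lambda)$ in $U(\mathfrak n^\vee)^*$. By \cite[Corollary 10.4]{K}, the image is the annihilator of $\sum_ie_i^{\lambda_i+1}U(\mathfrak n^\vee)$. Any isomorphism as in the statement respects these embeddings, which gives uniqueness.

By semicontinuity of $\eta_i$, the subspace $H(\lambda)$ is a submodule. It vanishes in degree $(\lambda_i+1)\alpha_i$, because $\eta_i=n$ on $\cF^{n\alpha_i}$. Hence $H(\lambda)\subset V(\lambda)$.

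Let $b\in\bB(\lambda)\cap\bB_\alpha$, and suppose that $r=\langle\lambda-\alpha,\alpha_i^\vee\rangle$ is positive. Then
\[
\bv_i+r-l_i(b)=\lambda_i-\varepsilon_i(b)\le\lambda_i.
\]
So $\tilde f_i^{\,r}b\in\bB(\lambda)$ by Lemma \ref{lem:perfect}(3). Its weight is the $i$-th reflection of $\lambda-\alpha$. By induction on length in the Weyl group, $H(\lambda)$ contains all extremal weight spaces of $V(\lambda)$, these being one dimensional. They generate $V(\lambda)$ over $\mathfrak n^\vee$, since $V(\lambda)$ is the union of its Demazure modules. Thus $H(\lambda)=V(\lambda)$. Letting all $\lambda_i$ grow gives $H=U(\mathfrak n^\vee)^*$.
\end{proof}

\section{Attracting sets}\label{sec:attr}

In this section $\cM=\cM(\lambda,\mu)$, and $\IC$ is its intersection complex, normalized to be perverse. The variety $\cM$ has finitely many symplectic leaves, which are locally closed subvarieties; see \cite{Be}, and \cite[\S2.1]{W2} for symmetrizers.

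\subsection{Poisson subvarieties}

\begin{Proposition}\label{prop:poisson}
Let $Y\subset\cM$ be an irreducible closed Poisson subvariety, and $k=\dim\overline{\pi(Y)}$. Then $\dim Y=2k$, and the nonempty fibers of $\pi|_Y$ have pure dimension $k$. They meet the open leaf of $Y$ in Lagrangian subvarieties.
\end{Proposition}

\begin{proof}
We first bound the fibers. Let $\mathcal C\subset\CC^X$ be the zero set of the top degree forms of the elements of $\Lambda\cap I(Y)$. It has dimension $k$. Let $J\supset I(Y)$ be the ideal of a fiber. Let $\gr J\subset\gr\cA$ be the ideal whose degree $\nu$ part consists of the $x^\nu$-terms of those elements of $J$ with exponents in the convex hull of $\WW\nu$. Put $R=\gr\cA/\gr J$. Each $R_\nu$ has dimension at most $\#\WW$.

Suppose that $\nu$ is dominant and that $d\nu=(d_p\nu_p)_p$ is not in $\mathcal C$. Choose $a\in\Lambda\cap I(Y)$, of degree $r$, whose top form $\bar a$ does not vanish at $d\nu$. By \eqref{eq:bracket}, $\{m_\nu,f\}=m_\nu\,\partial_{d\nu}f$ for $f\in S$. Bracketing $a$ with $M_{\nu,1}$ repeatedly, $r$ times, gives an element of $I(Y)$ with leading term $r!\,\bar a(d\nu)m_\nu^r$. Since $(fm_\nu)^{r+1}=m_\nu^r\cdot f^{r+1}m_\nu$, all elements of $R_\nu$ are nilpotent.

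For a graded prime $\mathfrak q$ of $R$, the degrees occurring in $R/\mathfrak q$ thus form a monoid which $\nu\mapsto d\nu$ maps into $\mathcal C$. The Zariski closure of a submonoid of $\ZZ^X$ is its linear span, so this monoid has rank at most $k$. The Noetherian ring $R$ has a finite filtration by shifts of such $R/\mathfrak q$. Hence $\sum_{\nu\in\Omega}\dim R_\nu=O(n^k)$ for $\Omega=[-n,n]^X$. This sum bounds the dimension of the image of $\cA_\Omega$ in $\cA/J$. These images form an exhaustive algebra filtration, so $\cA/J$ has Krull dimension at most $k$. In particular $\dim Y\le2k$.

For a general $y\in Y$, the divisor $\pi(y)$ has $k'\ge k$ distinct nonzero points. Factorization splits off $k'$ factors $\cM^{\beta_a}$ near $y$. Let $h_a$ be the sum of the variables $w_p$ in the $a$-th factor. Then
\[
\{h_a,h_{a'}\}=0,\qquad\{s_{\beta_a},h_{a'}\}=\delta_{aa'}N|\beta_a|\,s_{\beta_a}.
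\]
So the Poisson tensor has rank at least $2k'$ at $y$, and $\dim Y\ge2k$. This proves the assertions on dimension.

For the last assertion we may assume $k>0$. Compose $\pi$ with a finite map $\overline{\pi(Y)}\to\BA^k$. On the open leaf, with symplectic form $\omega$, we get a map with $k$-dimensional fibers and Poisson commuting components. Its general fibers are Lagrangian. Let $K$ be a component of any fiber. Take a general line through its image, with a coordinate $t$ vanishing there. Then $K$ lies in a $(k+1)$-dimensional component $K'$ of the preimage of the line, and $dt\wedge\omega=0$ on $K'$. Near a general point of a divisor over $K$ in the normalization of $K'$, we have $t=t_1^e$ for an analytic coordinate $t_1$. So $dt_1\wedge\omega=0$, and $\omega$ vanishes on $K$.
\end{proof}

\begin{Proposition}\label{prop:ic}
Let $K\subset\pi^{-1}(0)$ be a closed subvariety of $\cM$. Then $H^n_c(K,\IC)=0$ for $n>0$. Dually, $H^n_K(\cM,\IC)=0$ for $n<0$. Restriction to the smooth locus gives an isomorphism $H^0_K(\cM,\IC)\cong H^{BM}_{2|\alpha|}(K)$.
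\end{Proposition}

\begin{proof}
Let $\Sigma$ be the singular locus of $\cM$. Local Hamiltonian flows preserve $\Sigma$ and $\IC$. So the closure of the support of $\mathcal H^{-j}(\IC)|_\Sigma$ is a Poisson subvariety. Its dimension is less than $j$. By Proposition \ref{prop:poisson} it meets $K$ in dimension less than $j/2$. Therefore $H^n_c(K\cap\Sigma,\IC)=0$ for $n\ge0$. Similarly $\dim K\le|\alpha|$ and $\dim(K\cap\Sigma)<|\alpha|$. The vanishing follows, and we have an exact sequence
\[
H_c^{-1}(K\cap\Sigma,\IC)\to H_c^{2|\alpha|}(K\setminus\Sigma)\to H_c^0(K,\IC)\to0.
\]
As a mixed Hodge module, $\IC$ is pure of weight $2|\alpha|$. Pullback and compactly supported pushforward do not raise weights \cite{Sa}. So the first term has weights at most $2|\alpha|-1$, while the second is pure of weight $2|\alpha|$. Hence the first map is zero. Now dualize.
\end{proof}

\subsection{Two dimension estimates}

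\begin{Lemma}\label{lem:pure}
Let $\CC^\times$ act on an irreducible affine variety $Y$ with a single fixed point $o$. Let $Y^+$ and $Y^-$ be the attracting and repelling sets. Then every component of $Y^+$ has dimension at least $\dim Y-\dim Y^-$.
\end{Lemma}

\begin{proof}
The set $Y^+$ is the zero set of the functions of negative weight, and $Y^-$ that of the functions of positive weight. Choose $\dim Y^-$ homogeneous functions of negative weight whose only common zero on the cone $Y^-$ is $o$. A given component of $Y^+$ lies in a component $Y'$ of their zero set in $Y$. We have $o\in Y'$ and $\dim Y'\ge\dim Y-\dim Y^-$. It suffices to show that $R=\CC[Y']$ has no nonzero elements of negative weight, for then $Y'\subset Y^+$.

Suppose it has some. Let $\mathfrak m\subset R_0$ be the ideal of $o$. Each $R_n$ is a finitely generated torsion free $R_0$-module. So $R_n/\mathfrak mR_n\ne0$ for infinitely many $n<0$. The finitely generated algebra $R/\mathfrak mR$ therefore has a non-nilpotent homogeneous element $g$ of negative weight. Choose a zero $y\in Y'$ of $\mathfrak m$ with $g(y)\ne0$. If $g'$ has positive weight, then some $g^a(g')^c$ with $a,c>0$ lies in $\mathfrak m$, so $g'(y)=0$. Thus $y\in Y^-\cap Y'=\{o\}$, contradicting $g(y)\ne0$.
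\end{proof}

Let $\varrho\colon\cM\to Z^\alpha$ be the morphism given by $\tau\colon\cA_0^+\cong\cA^+\subset\cA$.

\begin{Lemma}\label{lem:fiber}
If $y\in\cF^\beta\subset Z^\alpha$, then $\dim\varrho^{-1}(y)\le|\alpha|-|\beta|$.
\end{Lemma}

\begin{proof}
The images $G_n$ of $\cA_{\ell\le n}$ form an exhaustive algebra filtration of $\CC[\varrho^{-1}(y)]$. Elements of $\cA^+$ restrict to constants. So by Lemma \ref{lem:basic}(1), $G_n$ is spanned by the $M_{\nu,f}$ with $\nu\in\ZZ_{\le0}^X$ and $\ell(\nu)\le n$. Each $\nu$ contributes at most $\#\WW$ dimensions.

Suppose that $\nu$ has more than $\bv_i-\beta_i$ nonzero entries in some $X_i$. Then the supports of $\nu$ and $\nu_\beta$ overlap, so $\ell(\nu+\nu_\beta)<\ell(\nu)$. Hence $\tau(\sigma_\beta)M_{\nu,f}\in\cA_{\ell\le\ell(\nu)-1}$. Since $\sigma_\beta(y)\ne0$, the restriction of $M_{\nu,f}$ lies in $G_{\ell(\nu)-1}$, and it can be omitted from the spanning set. The remaining $\nu$ with $\ell(\nu)\le n$ number $O(n^{|\alpha|-|\beta|})$.
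\end{proof}

\subsection{The Satake correspondence}\label{subsec:satake}
For a cocharacter $\chi$ of $T$, let $\fA_\chi\subset\cM$ be the set of $y$ such that $\lim_{t\to0}\chi(t)y$ exists. Let $y\in\fA_\chi$, and let $\beta$ be the degree of the part of the divisor $\pi(y)$ away from $0$. By factorization, $s_\beta$ is an invertible function on the fiber of $\pi$ through $y$. The limit lies in this fiber, so
\begin{equation}\label{eq:weightzero}
s_\beta\text{ has weight zero under }\chi.
\end{equation}

Call $\chi$ \emph{generic} if $\cM^\chi=\cM^T$ and no $s_\beta$ with $0<\beta\le\alpha$ has weight zero. Then $\fA_{\pm\chi}\subset\pi^{-1}(0)$. Call $\chi$ \emph{negative} if all its entries are negative. Since $\cA=\cA^+\cA^-$, negative cocharacters are generic, and they all have the attracting set
\[
\fA(\lambda,\mu)=\varrho^{-1}(\cF^0).
\]
The hyperbolic stalk is $\Phi_\chi(\IC)=H^*_{\fA_\chi}(\cM,\IC)$. We write $\Phi$ when $\chi$ is negative.

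\begin{Theorem}\label{thm:satake}
Let $\g$ be any symmetrizable Kac-Moody algebra, and $\lambda$ a dominant coweight.

\textup{(1)} The set $\cM(\lambda,\mu)^T$ is a point if $V(\lambda)_\mu\ne0$, and is empty otherwise.

\textup{(2)} Let $\chi$ be generic. Every component of $\fA_\chi$ has dimension $|\alpha|$. The intersection of $\fA_\chi$ with each symplectic leaf is empty or Lagrangian. The stalk $\Phi_\chi(\IC)$ is concentrated in degree zero, where it equals $H^{BM}_{2|\alpha|}(\fA_\chi)$.

\textup{(3)} The components of $\fA(\lambda,\mu)$ are the closures in $\cM(\lambda,\mu)$ of the $b\in\bB(\lambda)\cap\bB_\alpha$. Consequently
\[
\bigoplus_\mu\Phi\bigl(\IC(\cM(\lambda,\mu))\bigr)=H(\lambda)\cong V(\lambda).
\]
The summand indexed by $\mu$ is the weight space $V(\lambda)_\mu$, and $e_i\in\g^\vee$ acts by \eqref{eq:e}.
\end{Theorem}

\begin{proof}
As $\cA=\cA^+\cA^-$ and $(\cA^\pm)^T=\Lambda$, the map $\pi$ is injective on $\cM^T$. By \eqref{eq:weightzero} its image lies in $\{0\}$. So there is at most one fixed point.

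(2) Let $Y$ be the closure of a leaf, and suppose that it meets $\fA_\chi$. It is $T$-stable, so it contains the fixed point. By Proposition \ref{prop:poisson}, both $Y\cap\fA_{\pm\chi}$ have dimension at most $\frac12\dim Y$. By Lemma \ref{lem:pure}, all their components have exactly this dimension. So they are components of $Y\cap\pi^{-1}(0)$, and they are Lagrangian in the leaf. The case $Y=\cM$ gives the first assertion. Braden's theorem \cite[Theorem 1]{Br} gives
\[
H^n_{\fA_\chi}(\cM,\IC)\cong H^n_c(\fA_{-\chi},\IC).
\]
By Proposition \ref{prop:ic}, the left side vanishes for $n<0$ and the right side for $n>0$. The same proposition computes degree zero.

(3) Since $\cA=\cA^+\cA^-$, the set $\fA(\lambda,\mu)$ embeds in the central fiber of $\Spec\cA^-=\Spec\cA_0^-$. The involution $*$ of $\cA_0$ identifies this fiber with $\overline\cF{}^\alpha$, and $s^{-1}$ with $s$. So the locus $s^{-1}=0$ in $\fA(\lambda,\mu)$ has dimension less than $|\alpha|$. By (2), each component of $\fA(\lambda,\mu)$ is therefore the closure of some $b\in\bB_\alpha$.

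The coefficient of $z^{-r-1}$ in $B_i/A_i$ is $\sum_{p\in X_i}w_p^rx_p$, and $\tau$ raises $r$ by $\lambda_i$. Thus $b\in\bB(\lambda)$ if and only if all $B_i$ vanish on $\varrho(b)$. This is certainly the case if $\varrho(b)=\cF^0$.

Conversely, let $b\in\bB(\lambda)\cap\bB_\alpha$. Let $\cF^\beta$ be the stratum of \eqref{eq:strata} containing the image of its generic point under $\varrho$. By Lemma \ref{lem:fiber}, $\overline{\varrho(b)}$ has dimension at least $|\beta|$. So it is the closure of some $b'\in\bB_\beta$. All $\eta_i(b')$ vanish, so $b'\in H(0)$. By Theorem \ref{thm:module}, $H(0)=H_0$. Hence $\beta=0$ and $b\subset\fA(\lambda,\mu)$. The rest of (3) follows from (2) and Theorem \ref{thm:module}.

(1) A fixed point exists exactly when $\fA(\lambda,\mu)$ is nonempty. Apply (3).
\end{proof}

\section{Reduction to rank one}\label{sec:levi}

\subsection{Type $A_1$}
The Coulomb branch of type $A_1$ with gauge rank $n$ and framing $\kappa$ is
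\[
\cW^\kappa_n=\{(A,B,C):A\text{ monic of degree }n,\ \deg B,\deg C<n,\ BC\equiv z^\kappa\bmod A\},
\]
see \cite[\S2(xii), Theorem 3.10]{BFN3}. For $r\le\min(n,\kappa/2)$, multiplication by $z^r$ embeds $\cW^{\kappa-2r}_{n-r}$ in $\cW^\kappa_n$. Factorization adds a divisor $A''$, prime to $zA'$, to a triple $(A',B',C')$ by the rule
\begin{equation}\label{eq:fact1}
A=A'A'',\qquad B\equiv B'A''\bmod A',\qquad C\equiv C'/A''\bmod A',
\end{equation}
with $B$ an arbitrary unit modulo $A''$. This rule is compatible with the embeddings.

For $a+c\le\kappa$, consider the affine space
\[
K_{a,c}=\{A=z^{a+c},\ z^c\mid B,\ z^a\mid C\}\subset\cW^\kappa_{a+c}
\]
of dimension $a+c$. The attracting set of $\cW^\kappa_c$ is $K_{0,c}$ if $c\le\kappa$, and is empty otherwise.

Let $\psi$ denote specialization of cycles along the line $\mathbb L$, as in \S\ref{subsec:operators}. For $a+c<\kappa$, the closure of the family obtained from $K_{a,c}$ is the irreducible hypersurface
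\[
A=z^{a+c}(z-w),\quad B=z^c\hat B,\quad C=z^a\hat C,\qquad\hat B(w)\hat C(w)=w^{\kappa-a-c},
\]
where $\deg\hat B\le a$ and $\deg\hat C\le c$. Setting $w=0$, we obtain
\begin{equation}\label{eq:pascal}
\psi[K_{a,c}]=[K_{a+1,c}]+[K_{a,c+1}].
\end{equation}

\subsection{Nakajima's operators}
Fix $\lambda$, a vertex $i$, and the $\bv_j$ with $j\ne i$. Put $\kappa=\lambda_i+k_i$. Let $\cM_n$ be the framed Coulomb branch with $\bv_i=n$. Let $\chi_i$ be a cocharacter whose $i$-th entry is zero and whose other entries are negative. Consider the limit map and the inclusion
\[
\cM_n^{\chi_i}\xleftarrow{\ \mathsf p\ }\fA_{\chi_i}\xrightarrow{\ \mathsf j\ }\cM_n,
\]
and put $\cP_n=\mathsf p_*\mathsf j^!\IC(\cM_n)$.

Put $(A,B,C)=(A_i,\tau(B_i),C_i)$. Then $BC-AD=z^{\lambda_i}P_i$ for some $D\in\cA[z]$. By \eqref{eq:plus} and the rank one case, the $\chi_i$-invariants of $\cA^+$ are generated over $\Lambda$ by the coefficients of $B$. Applying $*$, those of $\cA^-$ are generated by the coefficients of $C$. By \eqref{eq:weightzero}, $A_j=z^{\bv_j}$ on $\fA_{\chi_i}$ for $j\ne i$. Therefore $(A,B,C)$ is a closed embedding of the reduced fixed locus $\cM_n^{\chi_i}$ in $\cW^\kappa_n$. Factorization of $\cM_n$ restricts to \eqref{eq:fact1}. The attracting set for a negative cocharacter is $\mathsf p^{-1}\{B=0\}$.

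\begin{Theorem}\label{thm:levi}
\textup{(1)} There is a decomposition
\[
\cP_n\cong\bigoplus_{0\le r\le\min(n,\kappa/2)}\mathsf M_r\otimes\IC(\cW^{\kappa-2r}_{n-r}),
\]
and factorization identifies the multiplicity spaces $\mathsf M_r$ for different $n$.

\textup{(2)} In the resulting decomposition
\[
\bigoplus_n\Phi(\IC(\cM_n))=\bigoplus_r\bigoplus_{c=0}^{\kappa-2r}\mathsf M_r\otimes[K_{0,c}],
\]
the action of Theorem \ref{thm:satake} is given by
\[
e_i(\zeta\otimes[K_{0,c}])=c\,\zeta\otimes[K_{0,c-1}],\qquad f_i(\zeta\otimes[K_{0,c}])=(\kappa-2r-c)\,\zeta\otimes[K_{0,c+1}].
\]
\end{Theorem}

In other words, $e_i$ and $f_i$ are the factorization isomorphisms tensored with the operators of type $A_1$. This is the construction proposed in \cite[\S1(ii)]{N}.

\begin{proof}
(1) By \cite[Theorem 2]{Br}, $\cP_n$ is a direct sum of shifted simple perverse sheaves. We use induction on $n$. Away from the central fiber, factorization identifies $\cP_n$ \'etale locally with $\cP_{n'}\boxtimes\CC[2(n-n')]$ for some $n'<n$. So a summand not supported in the central fiber is unshifted, and its support is some $\cW^{\kappa-2r}_{n-r}$ with $r<n$. The chart with $n'=r$ restricts to an isomorphism from an open subset of $\{(z^r,0,0)\}\times\cM^{(n-r)\alpha_i}$ onto an open subset of this support. Hence the local system is constant. Its fiber is the multiplicity space $\mathsf M_r$ of the skyscraper sheaf in $\cP_r$.

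It remains to treat summands supported in the central fiber. The derivation $\delta=\tau\delta_i\tau^{-1}$ is locally nilpotent on $\tau(\cA_0)\supset\cA$ by Lemma \ref{lem:flow}. It preserves $\cA$, since its Hamiltonian lies in $\cA^+$. So $\delta$ and $*\delta*$ give actions of the additive group on $\cM_n$ which commute with $\chi_i$. They preserve the support of each summand. They act by $A\mapsto A+tB$ and $A\mapsto A\pm tC$. A support in the central fiber is therefore the point $(z^n,0,0)$, and this point is fixed by $\delta$.

Applying $\delta$ to $BC-AD=z^{\lambda_i}P_i$ gives $\delta C\equiv D\bmod A$, because $B$ is generically invertible modulo $A$. At our point $D=-z^{\kappa-n}$. So $2n\le\kappa$, and the point is $\cW^{\kappa-2n}_0$. The summand contributes to $\Phi(\IC(\cM_n))$, so it is unshifted by Theorem \ref{thm:satake}(2).

(2) For a complex $\mathcal K$, let $\mathbb H(\mathcal K)$ be its degree zero cohomology with supports in the central fiber. Base change and Proposition \ref{prop:ic} identify $\mathbb H(\cP_n)$ with the space of $|\alpha|$-dimensional cycles in $\fA_{\chi_i}\cap\pi^{-1}(0)$. Restriction to the open subset $\cM^\alpha$ gives a map $\mathbb H(\cP_n)\to H_\alpha$.

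Specialization can also be defined on these groups. Suppose that factorization identifies $\mathcal K_{n+1}$ with $\mathcal K_n\boxtimes\CC[2]$. A class $v\in\mathbb H(\mathcal K_n)$ gives the class $v\boxtimes[d\log w/2\pi\sqrt{-1}]$ of degree $-1$ for the $!$-restriction of $\mathcal K_{n+1}$ to $\pi^{-1}(\mathbb L\setminus0)$. The connecting homomorphism for $\pi^{-1}(0)\subset\pi^{-1}(\mathbb L)$ sends it to a class $\psi v\in\mathbb H(\mathcal K_{n+1})$. This construction is natural in the complexes, and it commutes with $\mathsf p_*\mathsf j^!$ by base change. For an intersection complex it is specialization of cycles, as one sees on the smooth locus. So it acts by $1\otimes\psi$ in the decomposition (1), and it restricts to $\psi_i$ on $H$.

Let $\zeta\in\mathsf M_r$ and $a+c\le\kappa-2r$. Let $\zeta_{a,c}\in H$ be the image of $\zeta\otimes[K_{a,c}]\in\mathbb H(\cP_{r+a+c})$. It is supported on $\mathsf p^{-1}(K_{a,c})$. By \eqref{eq:pascal},
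\begin{equation}\label{eq:rec}
\psi_i\zeta_{a,c}=\zeta_{a+1,c}+\zeta_{a,c+1}\qquad(a+c<\kappa-2r).
\end{equation}

We claim that $e_i\zeta_{a,0}=0$. By \eqref{eq:wedge}, $\phi_i\wedge P_i\,uF_i\xi_i\equiv0\bmod A_i$. Contracting with the $F_i\xi_i$-coordinate gives $B_iP_i\,uF_i\xi_i\equiv P_i\phi_i\equiv B_iC_i\phi_i$. Since $B_i$ is generically invertible modulo $A_i$, we get
\[
P_i\,uF_i\xi_i\equiv C_i\phi_i\bmod A_i\qquad\text{on }\cM^\alpha.
\]
On a component $b$ of $\zeta_{a,0}$ we have $C_i=0$. Hence $l_i(b)\le k_i-\bv_i$, that is, $\varepsilon_i(b)=0$. The claim follows from Lemma \ref{lem:perfect}(1).

The claim, \eqref{eq:rec} and $[e_i,\psi_i]=1$ give $e_i\zeta_{a,c}=c\,\zeta_{a,c-1}$ by induction on $c$. The case $a=0$ is the formula for $e_i$. The element $[e_i,f_i]$ acts on $\zeta_{0,c}$ by $\kappa-2r-2c$. In a finite dimensional $\mathfrak{sl}_2$-module, $f$ is determined by $e$ and $h$. This gives the formula for $f_i$.
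\end{proof}

\end{document}
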